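\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\renewcommand{\theenumi}{\roman{enumi}}
\numberwithin{equation}{section}
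\calclayout

\title[Lower central series of regular branch groups]
{On the lower central series of regular branch groups: growth and finite width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Groups acting on trees, branch groups, lower central series, lower central width, Perron numbers}
\subjclass[2020]{20E08, 20F14, 20E18}

\begin{document}

\begin{abstract}
We determine, up to constant factors, the growth of the lower central series of every finitely generated regular branch pro-$p$ group, and of every finitely generated just infinite regular branch group.
Unless the series stabilises, $\log|G:\gamma_i(G)|$ has order $i^{\log d/\log\lambda}$, where $d$ is the degree of the tree and $\lambda$ is an algebraic integer, some power of which is a Perron number.
All large powers of every Perron number occur as $\lambda$.
We also characterise the groups of finite width: they are those that act uniserially on the permutation modules of the levels of the tree, and this can be tested on a single level.
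In particular, the generalised Fabrykowski-Gupta groups of prime power degree have finite width, as conjectured by Bartholdi, Eick, and Hartung.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an alphabet with $d\ge 2$ letters.
The words over $X$ are the vertices of the \emph{$d$-adic tree} $\TT$, whose $n$th level is $X^n$.
Many of the best known subgroups of $\Aut(\TT)$ are \emph{regular branch groups}.
Such a group has a subgroup $K$ of finite index that contains $d$ commuting copies of itself, one on each subtree below the root (see Section~\ref{sec:prelim} and \cite{BGS}).
Examples are the Grigorchuk group \cite{Gri80}, the Gupta-Sidki groups \cite{GS}, and all GGS-groups of prime degree with non-constant defining vector \cite{FZ}.
These groups are just infinite, and their closures in $\Aut(\TT)$ are pro-$p$ groups.

\vspace{8pt}

A group $G$ has \emph{finite lower central width} if the indices $|\gamma_i(G):\gamma_{i+1}(G)|$ are bounded.
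For pro-$p$ groups this condition generalises finite coclass, and the classification of the just infinite groups that satisfy it is a long-standing goal \cite{KLP}.
Branch groups entered this subject through the work of Rozhkov \cite{Rozhkov} and of Bartholdi and Grigorchuk \cite{BG}.
They showed that the Grigorchuk group has finite width, so that its completion is a counterexample to a classification conjectured by Zelmanov.
This raises two questions: which branch groups have finite width, and how fast does the lower central series grow for the others?

\vspace{8pt}

So far the answers have been found one family at a time.
Bartholdi \cite{Bartholdi} proved that the Fabrykowski-Gupta group has finite width, whereas the Lie algebra of the Gupta-Sidki $3$-group has Gelfand-Kirillov dimension $\log 3/\log(1+\sqrt2)$.
The twisted twin of the Grigorchuk group has finite width, by Bartholdi and Siegenthaler \cite{BS}.
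On the basis of computer calculations, Bartholdi, Eick, and Hartung \cite{BEH} conjectured that the generalised Fabrykowski-Gupta groups have finite width, equal to $2$ if the degree is a prime.
Fern\'andez-Alcober, Garciarena, and Noce \cite{FGN} settled the case of prime degree by computing the whole lower central series of the GGS-groups of FG-type, and they proposed to study the remaining non-periodic regular branch GGS-groups.
Independently, Klopsch and Thillaisundaram \cite{KT} bounded the width of the closures of the non-periodic regular branch multi-EGS groups and of the regular branch \v{S}uni\'c groups.

\vspace{8pt}

In this paper we answer both questions for the whole class of just infinite regular branch groups.
We treat abstract subgroups and closed subgroups of $\Aut(\TT)$ together, and we assume neither contraction nor the congruence subgroup property.
The answers are expressed through the following invariant.

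\begin{definition}
\label{def:lambda}
A self-similar level-transitive group $G\le\Aut(\TT)$ is \emph{of $p$-type}, for a prime $p$, if the permutation group that it induces on $X$ is a $p$-group.
In this case, let $V_n=\F_p[X^n]$ be the permutation module of the $n$th level, and let $I$ be the augmentation ideal of $\F_p[G]$.
The \emph{Loewy length} $L_n$ of $V_n$ is the least $\ell$ such that $V_nI^{\ell}=0$, and we set
\[
\lambda(G)=\lim_{n\to\infty}L_n^{1/n}.
\]
\end{definition}

The limit exists by Proposition~\ref{prop:mult}.
We have $L_n\le d^n$, with equality if and only if $V_n$ is \emph{uniserial}, that is, has a unique composition series.

Below, $D_i(G)$ is the $i$th term of the Zassenhaus series for the prime $p$, and $f\asymp g$ means that $f/g$ lies between two positive constants.
A \emph{Perron number} is a real algebraic integer greater than $1$ and greater than the absolute value of each of its other conjugates.

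\begin{maintheorem}
\label{thmA}
Let $G$ be a finitely generated just infinite regular branch group on the $d$-adic tree.
If $G$ is not of $p$-type for any prime $p$, then its lower central series stabilises.
If $G$ is of $p$-type and $\lambda=\lambda(G)$, then the following hold:
\begin{enumerate}
\item
We have $1<\lambda\le d$, and both $L_n$ and the nilpotency class of $G/\St_G(n)$ are $\asymp\lambda^n$.
\item
For $i\ge 2$,
\[
\log|G:\gamma_i(G)|\asymp\log|G:D_i(G)|\asymp i^{\alpha},
\qquad\text{where }\ \alpha=\frac{\log d}{\log\lambda}.
\]
\item
The number $\lambda$ is the spectral radius of a matrix with non-negative integer entries.
In particular, it is an algebraic integer, and some power of it is a Perron number.
\end{enumerate}
\end{maintheorem}

A finitely generated regular branch pro-$p$ group is automatically just infinite (Lemma~\ref{lem:ji}), so the theorem covers all of these groups.
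By (ii), the graded Lie algebra $\bigoplus_i(\gamma_i(G)/\gamma_{i+1}(G))\otimes\F_p$ has Gelfand-Kirillov dimension $\alpha$.
Our second theorem characterises the case $\alpha=1$.

\begin{maintheorem}
\label{thmB}
Let $G$ be a just infinite regular branch group of $p$-type on the $d$-adic tree, generated by $r$ elements.
Then the following are equivalent:
\begin{enumerate}
\item $G$ has finite lower central width.
\item The indices $|D_i(G):D_{i+1}(G)|$ are bounded.
\item The indices $|N:[N,G]|$ are bounded, as $N$ runs over all normal subgroups of $G$.
\item $\lambda(G)=d$.
\item $V_n$ is uniserial for every $n$.
\item $V_{r+1}$ is uniserial.
\end{enumerate}
\end{maintheorem}

Thus there is a dichotomy: either the lower central factors have bounded order, or the logarithms of their orders grow on average like a positive power of $i$.
Condition (vi) decides between the two cases by a calculation in one finite quotient.
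The equivalence of (i) and (ii) answers, for this class of groups, a question in \cite{Bartholdi} on comparing the widths of different central series.
The criterion takes a particularly simple form in the following situations.

\begin{maincorollary}
\label{corC}
Let $G$ be as in Theorem~\ref{thmB}.
\begin{enumerate}
\item
If $d=2$, then $G$ has finite lower central width if and only if one of its generators acts as an odd permutation on level $r+1$.
\item
If some element of $G$ is transitive on every level, then $G$ has finite lower central width.
In particular, the generalised Fabrykowski-Gupta group of degree $d$ has finite lower central width for every prime power $d\ge3$.
\end{enumerate}
\end{maincorollary}

Part (ii) completes the proof of the conjecture on finite width in \cite{BEH} (see the introduction and Section~7.2 of the arXiv version of that paper).
Finally, we show that the restriction on $\lambda$ in Theorem~\ref{thmA} is the only one, up to taking powers.

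\begin{maintheorem}
\label{thmD}
Let $p$ be a prime and let $\nu$ be a Perron number.
Then for every sufficiently large integer $N$ there is a finitely generated regular branch pro-$p$ group $G$ with $\lambda(G)=\nu^N$.
\end{maintheorem}

The proofs are organised as follows.
\begin{enumerate}
\item
In Section~\ref{sec:loewy} we show that $\gamma_{L_n}(G)$ lies between the $n$th level stabiliser and a subgroup of comparable logarithmic index, and that $L_n$ is multiplicative up to a constant.
This gives parts (i) and (ii) of Theorem~\ref{thmA}.
\item
Part (iii) is proved in Section~\ref{sec:proofA}.
Taking sections at a vertex transforms filtrations of the group into new filtrations.
We show that the orbit of the Zassenhaus filtration is described by finitely many real parameters, and we find a filtration that is multiplied by $\lambda$ on a set of generators.
\item
Section~\ref{sec:width} contains the proofs of Theorem~\ref{thmB} and Corollary~\ref{corC}.
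The idea of bounding the width by means of uniserial modules comes from \cite{BG}, and it is also the basis of \cite{FGN,KT}.
The new points are that it works in general, and that uniseriality is necessary.
\item
In Section~\ref{sec:values} we compute $\lambda$ for a family of spinal groups, which is large enough to prove Theorem~\ref{thmD}.
\end{enumerate}

Unlike \cite{Bartholdi,FGN}, we do not compute the individual indices $|\gamma_i(G):\gamma_{i+1}(G)|$.
The formulas known in the case of finite width suggest a problem, which we leave open: is the sequence of these indices $p$-automatic for every group satisfying the conditions of Theorem~\ref{thmB}?

\vspace{8pt}

\noindent
\textit{Notation.}
Groups act on the right, $g^h=h^{-1}gh$, $[g,h]=g^{-1}g^h$, and iterated commutators are left-normed.
When $G$ is a closed subgroup of $\Aut(\TT)$, subgroups are closed, homomorphisms are continuous, and generation is topological.
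We write $\St_G(n)$ for the pointwise stabiliser of $X^n$ in $G$, and $G_n=G/\St_G(n)$.
The Zassenhaus series is defined by $D_1(G)=G$ and $D_i(G)=[D_{i-1}(G),G]\,D_{\lceil i/p\rceil}(G)^p$.
We use its standard properties, for which we refer to \cite[Chapters 11 and 12]{DDMS}.
In particular, $\gamma_i(G)\le D_i(G)$, and $g-1$ acts on $V_n$ as an element of $I^i$ whenever $g\in D_i(G)$.

\section{Preliminaries and uniseriality in self-similar groups}
\label{sec:prelim}

This section collects the facts about regular branch groups that we need, and then reduces uniseriality of all the modules $V_n$ to that of one of them.

The \emph{section} $g|_v$ of $g\in\Aut(\TT)$ at a vertex $v$ is defined by $(vw)g=(vg)(w\,g|_v)$.
We write $v*h$ for the automorphism that has section $h$ at $v$ and fixes all words not beginning with $v$.
Then
\begin{equation}
\label{eq:conj}
(v*h)^g=(vg)*h^{g|_v}.
\end{equation}
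For a subgroup $K$, let $X^n*K$ be the direct product of the groups $v*K$ with $v\in X^n$.
A group $G\le\Aut(\TT)$ is \emph{self-similar} if it contains all sections of its elements.
It is \emph{regular branch over $K$} if it is self-similar and transitive on every level, and $K$ is a subgroup of finite index with $X*K\le K$.
By \eqref{eq:conj}, if $G$ is self-similar and $M\trianglelefteq G$, then $G$ normalises $X^n*M$.
Hence the normal core of $K$ has the same properties as $K$, and we always assume that $K\trianglelefteq G$.

If $G$ is self-similar and induces the group $Q$ on $X$, then $G_n$ embeds in the $n$-fold iterated wreath product of $Q$.
So if $G$ is of $p$-type, then every $G_n$ is a $p$-group and $d=p^k$ for some $k$.
The next lemma is standard (cf.\ \cite{Gri00}).

\begin{lemma}
\label{lem:normal}
Let $G$ be regular branch over $K$.
\begin{enumerate}
\item If $N\trianglelefteq G$ and $N\not\le\St_G(n)$, then $X^n*K'\le N$.
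\item We have $K''\ne1$, and $G$ is just infinite if and only if $|G:K'|$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
If $g\in N$ moves $v\in X^n$, then $[v*x,g,v*y]=v*[x^{-1},y]$ lies in $N$ for all $x,y\in K$.
Now (i) follows by transitivity.
If $1\ne H\le G$ satisfies $X*H\le H$, and $g\in H$ moves $v$, then $[v*g,g]$ is a non-trivial element of $H'$.
Applying this to $K$ and to $K'$ gives $K''\ne1$.
Finally, $\St_G(n)$ embeds in $G^{X^n}$, so
\begin{equation}
\label{eq:index}
|G:X^n*K'|\le|G_n|\,|G:K'|^{d^n}\le\big(|Q|\,|G:K'|\big)^{d^n}.
\end{equation}
Together with (i), this proves (ii).
\end{proof}

The relation between finite generation and just infiniteness of closed regular branch groups is studied by Radi in \cite{Radi}.
We need only the following case, for which we give a direct proof.

\begin{lemma}
\label{lem:ji}
A finitely generated closed regular branch group of $p$-type is just infinite.
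\end{lemma}

\begin{proof}
Let $G$ be such a group, regular branch over $K$, and put $e=|G:K|$.
Then $K$ is a finitely generated pro-$p$ group.
If $K/K'$ is infinite, there are a homomorphism $\chi\colon K\to\Z_p$ and $t\in K$ with $\chi(t)=1$.
The Frattini subgroup of $K$ is open, so it contains $X^j*K$ for some $j$.
Hence every homomorphism $K\to\Z_p$ maps $X^j*K$ into $p\Z_p$.
By induction on $m$, we get $\chi(X^{jm}*K)\le p^m\Z_p$.

Put $n=jm$ and $u=t^{ed^n}$.
If $v\in X^n$ lies in a cycle of $t$ of length $\ell$, then $\ell$ divides $d^n$, and $u|_v=h_v^{d^n/\ell}$ with $h_v=(t^{\ell}|_v)^e\in K$.
Thus $u$ is the product of the elements $v*u|_v\in K$.
Since $t$ commutes with $u$, it permutes these factors by conjugation, and $\chi$ takes the same value on the $\ell$ factors of a cycle.
Summing over one vertex $v$ from each cycle, we obtain
\[
ed^n=\chi(u)=d^n\sum_v\chi(v*h_v).
\]
So $p^m$ divides $e$ for every $m$, a contradiction.
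\end{proof}

We can now prove the first assertion of Theorem~\ref{thmA}.

\begin{proposition}
\label{prop:notp}
Let $G$ be finitely generated, just infinite, and regular branch over $K$.
If $G$ is not of $p$-type for any prime $p$, then $X*K'\le\gamma_i(G)$ for all $i$.
Hence the lower central series of $G$ stabilises.
\end{proposition}

\begin{proof}
As $G/G'$ is finite, $G/\gamma_i(G)$ is a finite nilpotent group.
So $\gamma_i(G)$ is an intersection of normal subgroups of prime power index.
None of them lies in $\St_G(1)$, and thus each of them contains $X*K'$ by Lemma~\ref{lem:normal}.
\end{proof}

Now let $G$ be of $p$-type, with $d=p^k$.
The group $Q$ lies in a Sylow $p$-subgroup of $\Sym(X)$.
Therefore we can identify $X$ with $\F_p^k$, and $X^n$ with $\F_p^{kn}$, in such a way that every $g\in G$ acts on the coordinates $y_0,y_1,\ldots$ by
\[
y_j\longmapsto y_j+t_j^g(y_0,\ldots,y_{j-1})
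\]
for some functions $t_j^g\colon\F_p^j\to\F_p$.
Let $\theta_j(g)$ be the sum of all values of $t_j^g$.
Then $\theta_j\colon G\to\F_p$ is a homomorphism, and
\begin{equation}
\label{eq:theta}
\theta_{j+k}(g)=\sum_{x\in X}\theta_j(g|_x).
\end{equation}
The following criterion is known; see \cite{CLST} and \cite[Chapter 4]{LGM}.
We include a proof, which uses Kaloujnine's notion of height \cite{Kaloujnine}.

\begin{lemma}
\label{lem:uniserial}
The module $V_n$ is uniserial if and only if $\theta_j\ne0$ for all $j<kn$.
\end{lemma}

\begin{proof}
Identify $V_n$ with the space of functions $X^n\to\F_p$.
It has a basis of monomials $y^a=\prod_j y_j^{a_j}$ with $0\le a_j<p$.
Give $y^a$ the height $\sum_j a_jp^j$, and let $U_h$ be the span of the monomials of height at most $h$, with $U_{-1}=0$.
The function $t_i^g$ has height at most $p^i-1$, and its coefficient at the monomial $(y_0\cdots y_{i-1})^{p-1}$ is $(-1)^i\theta_i(g)$.

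Let $y^a$ have height $h>0$, and expand $y^a\circ g-y^a$.
Each replacement of a factor $y_i$ with $t_i^g$ lowers the height, and so does each reduction of $y_l^p$ to $y_l$.
Height $h-1$ is reached only if there is a single replacement, by the top monomial of $t_i^g$, and no reduction.
This forces $i$ to be the least index with $a_i\ne0$.
Thus $y^a\circ g-y^a$ lies in $U_{h-1}$, and its coefficient at height $h-1$ is $(-1)^ia_i\theta_i(g)$.

If $\theta_j\ne 0$ for all $j<kn$, it follows by induction on $h$ that $U_hI=U_{h-1}$, and so $L_n=d^n$.
If $\theta_j=0$ for some $j<kn$, then $U_{p^j}/U_{p^j-2}$ is a trivial module of dimension $2$, and $V_n$ is not uniserial.
\end{proof}

\begin{corollary}
\label{cor:onelevel}
Let $G$ be of $p$-type and generated by $r$ elements.
Then all the modules $V_n$ are uniserial if and only if $V_{r+1}$ is, if and only if $\theta_{kr},\ldots,\theta_{kr+k-1}$ are all non-zero.
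\end{corollary}

\begin{proof}
The formula $(\tau\chi)(g)=\sum_{x\in X}\chi(g|_x)$ defines a linear endomorphism $\tau$ of $\Hom(G,\F_p)$, a space of dimension at most $r$.
By \eqref{eq:theta}, $\theta_{km+j}=\tau^m\theta_j$ for $0\le j<k$.
A vector that is killed by some power of $\tau$ is killed by $\tau^r$.
Now apply Lemma~\ref{lem:uniserial}.
\end{proof}

\section{The lower central series and the Loewy lengths of the levels}
\label{sec:loewy}

Here we prove parts (i) and (ii) of Theorem~\ref{thmA}.
We first study the sequence $L_n$, and then compare it with the lower central series.
We identify $V_{n+m}$ with $V_n\otimes V_m$, so that $(v\otimes u)g=vg\otimes u\,g|_v$ for $v\in X^n$ and $u\in V_m$.

\begin{proposition}
\label{prop:mult}
Let $G$ be of $p$-type.
\begin{enumerate}
\item
We have $L_{n+m}\le L_nL_m$.
Hence $\lambda=\lambda(G)$ exists, and $\lambda^n\le L_n\le d^n$.
\item
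If $G$ is regular branch over $K$ and $e=|G:K|$, then $L_{n+m}\ge L_nL_m/e$.
Hence $L_n\le e\lambda^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i)
The subspaces $V_n\otimes V_mI^j$, for $0\le j\le L_m$, form a chain of submodules of $V_{n+m}$.
Each factor is a direct sum of copies of $V_n$, and so is killed by $I^{L_n}$.
This gives the inequality, and Fekete's lemma gives $\lambda=\inf_n L_n^{1/n}$.

(ii)
Let $J$ be the augmentation ideal of $\F_p[K]$, put $U_j=V_mJ^j$, and let $\ell$ be least with $U_{\ell}=0$.
The $U_j$ are $G$-submodules, since $K$ is normal.
The group $G$ acts on each $U_j/U_{j+1}$ through a $p$-group of order at most $e$.
Hence $I^e$ kills these factors, and $L_m\le e\ell$.

Fix $v\in X^n$.
The space $vI^{L_n-1}=V_nI^{L_n-1}$ is non-zero and consists of fixed vectors.
By transitivity, there is $\xi\in I^{L_n-1}$ with $v\xi=\sum_{w\in X^n}w$.
Writing $\xi=\sum_g c_g\,g$, we have
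\[
(v\otimes u)\xi=\sum_{w\in X^n}w\otimes u\xi_w,
\qquad\text{where }\ \xi_w=\sum_{vg=w}c_g\,g|_v.
\]
The element $\xi_v\in\F_p[G]$ has augmentation $1$.
Hence it acts invertibly on $V_m$, and $U_j\xi_v=U_j$ for all $j$.
For $h\in K$ we have $v*h\in G$ and
\[
(v\otimes u)\,\xi\,(v*h-1)=v\otimes u\xi_v(h-1).
\]
Therefore $(v\otimes U_j)I^{L_n}$ contains $v\otimes U_{j+1}$.
It follows that $V_{n+m}I^{(\ell-1)L_n}$ contains $v\otimes U_{\ell-1}$, which is not killed by $\xi$.
So $L_{n+m}\ge\ell L_n\ge L_nL_m/e$.
Thus the sequence $L_n/e$ is supermultiplicative, whence $L_n/e\le\lambda^n$.
\end{proof}

\begin{proposition}
\label{prop:sandwich}
Let $G$ be of $p$-type and regular branch over $K$, and choose $j_0$ with $K\not\le\St_G(j_0)$.
Then for every $n\ge0$ we have
\[
X^{n+j_0}*K'\le\gamma_{L_n}(G)\le D_{L_n}(G)\le\St_G(n).
\]
Moreover, $\gamma_{L_n}(G)\not\le\St_G(n+j_0)$ and $|G_{n+j_0}|\ge p^{d^n}$.
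\end{proposition}

\begin{proof}
The group $D_{L_n}(G)$ acts trivially on $V_n$, which gives the last inclusion.

The image of $K$ in the $p$-group $G_{j_0}$ is a non-trivial normal subgroup.
So $K$ has a subgroup $K_0$ of index $p$ that contains $[K,G]$ and $K\cap\St_G(j_0)$.
By \eqref{eq:conj},
\[
(X^n*K)/(X^n*K_0)\cong V_n
\]
as $G$-modules.
No element of $X^n*K$ outside $X^n*K_0$ lies in $\St_G(n+j_0)$, and so $|G_{n+j_0}|\ge|V_n|=p^{d^n}$.
The subgroup $[X^n*K,G,\ldots,G]$, with $L_n-1$ copies of $G$, lies in $\gamma_{L_n}(G)$ and maps onto $V_nI^{L_n-1}\ne0$.
Hence $\gamma_{L_n}(G)\not\le\St_G(n+j_0)$, and Lemma~\ref{lem:normal} gives the first inclusion.
\end{proof}

\begin{proof}[Proof of parts (i) and (ii) of Theorem~\ref{thmA}]
By Proposition~\ref{prop:mult}, $\lambda^n\le L_n\le e\lambda^n$ and $\lambda\le d$.
By Proposition~\ref{prop:sandwich}, the class of $G_n$ is less than $L_n$, and the class of $G_{n+j_0}$ is at least $L_n$.
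The same proposition shows that no term of the lower central series is trivial, whereas $\bigcap_n\gamma_{L_n}(G)=1$.
So $L_n$ is unbounded and $\lambda>1$.
This proves (i).

Given $i\ge2$, let $n$ be the largest integer with $L_n\le i$.
Then $\lambda^n\asymp i$, so $d^n\asymp i^{\alpha}$, and
\[
X^{n+1+j_0}*K'\le\gamma_i(G)\le D_i(G)\le\St_G(n).
\]
By \eqref{eq:index}, $\log|G:\gamma_i(G)|=O(d^n)$.
If $n\ge j_0$, then $\log_p|G:D_i(G)|\ge d^{n-j_0}$.
This also holds for $n<j_0$, since $D_2(G)\ne G$.
Thus (ii) follows.
\end{proof}

\section{Proof of Theorem A}
\label{sec:proofA}

It remains to prove part (iii).
The first subsection introduces filtrations and an operator $F$ on them.
The second shows that the orbit of the Zassenhaus filtration under $F$ is governed by a self-map of a finite-dimensional cone.
In the third we find an eigenvector of this map.

\subsection{Filtrations}
\label{subsec:filtrations}

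A \emph{filtration} of a pro-$p$ group $H$ is a function $\omega\colon H\to(0,\infty]$ such that every $H_{\omega,t}=\{h\in H\mid\omega(h)\ge t\}$ is a closed subgroup, and
\[
\omega([x,y])\ge\omega(x)+\omega(y),
\qquad
\omega(x^p)\ge p\,\omega(x)
\]
for all $x,y\in H$.
The subgroups $H_{\omega,t}$ are then normal.
We call $\omega$ \emph{integral} if $\omega(h)$ is an integer for all $h\ne1$.
In this case
\[
\gr_{\omega}H=\bigoplus_{i\ge1}H_{\omega,i}/H_{\omega,i+1}
\]
is a graded restricted Lie algebra over $\F_p$, with operations induced by commutators and $p$th powers \cite{Lazard}.
Let $\rho(\omega)\le\infty$ be the least $\rho$ such that this restricted Lie algebra is generated by its components of degree at most $\rho$.
The Zassenhaus series defines an integral filtration $\zeta$, by $\zeta(h)=\sup\{i\mid h\in D_i(H)\}$, and $\rho(\zeta)=1$.

An integral filtration is bounded outside any open subgroup, by compactness.
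The next lemma rests on the choice of generators that Ershov and Jaikin-Zapirain use for their weighted Schreier formula \cite{EJ}.

\begin{lemma}
\label{lem:schreier}
Let $\omega$ be an integral filtration of $H$, and let $P$ be an open subgroup of index $p^s$.
If $\omega\le w$ on $H\smallsetminus P$, then
\[
\rho(\omega|_P)\le\rho(\omega)+s(p-1)w.
\]
\end{lemma}

\begin{proof}
By induction we may assume that $s=1$, so that $P$ is normal.
Choose $a\in H\smallsetminus P$ with $\omega(a)$ as large as possible.
Then $\gr_\omega P$ is a graded ideal of $\gr_\omega H$, which agrees with $\gr_\omega H$ in every degree other than $\omega(a)$, and
\[
\gr_\omega H=\gr_\omega P\oplus\F_p\,\overline a.
\]
In particular, $\omega(a)\le\rho(\omega)$.
Let $Y$ be the set of homogeneous elements of $\gr_\omega P$ of degree at most $\rho(\omega)$.
Then $Y$ and $\overline a$ generate $\gr_\omega H$.

Let $M\le\gr_\omega P$ be the restricted subalgebra generated by $\overline a^{[p]}$ and the elements $y(\ad\overline a)^j$, with $y\in Y$ and $0\le j<p$.
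As $(\ad\overline a)^p=\ad\overline a^{[p]}$, the derivation $\ad\overline a$ maps these generators into $M$, and therefore preserves $M$.
By Jacobson's formula for the $p$th power of a sum, $M+\F_p\overline a$ is a restricted subalgebra.
So it is the whole of $\gr_\omega H$, and $M=\gr_\omega P$.
The generators of $M$ have degree at most $\rho(\omega)+(p-1)\omega(a)$.
\end{proof}

Fix a letter $0\in X$.
For $H\le\Aut(\TT)$, let $H^{(n)}$ be the group of sections $h|_{0^n}$, where $h\in H$ fixes $0^n$.
Note that $(H^{(n)})^{(1)}=H^{(n+1)}$.

Suppose that $H$ is a closed pro-$p$ subgroup with $H^{(1)}=H$, and let $P$ be the stabiliser of $0$ in $H$.
Then $g\mapsto g|_0$ is an epimorphism $P\to H$.
For a filtration $\omega$ of $H$, we define
\[
(F\omega)(y)=\max\{\omega(g)\mid g\in P,\ g|_0=y\}.
\]
The maximum is attained, by compactness.
Thus $H_{F\omega,t}$ is the image of $P\cap H_{\omega,t}$, and $F\omega$ is again a filtration of $H$.
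The operator $F$ preserves the pointwise order and commutes with multiplication by positive constants.
Its iterates are given by
\begin{equation}
\label{eq:iterate}
(F^n\omega)(y)=\max\{\omega(g)\mid g\in H\text{ fixes }0^n,\ g|_{0^n}=y\}.
\end{equation}

\subsection{Reduction to finitely many parameters}

Let $G$ be as in Theorem~\ref{thmA}, of $p$-type and regular branch over $K$, with $d=p^k$.
The closure of $G$ satisfies the same hypotheses, by Lemma~\ref{lem:ji}, and has the same Loewy lengths.
So we assume that $G$ is closed.

Since $0*K\le K$, we have $K\le K^{(1)}\le K^{(2)}\le\cdots\le G$.
This chain stabilises, say at $H=K^{(n_0)}$.
Then $H$ is open in $G$ and $H^{(1)}=H$.
Let $\zeta$ be the Zassenhaus filtration of $G$, and put
\[
\omega_n=F^n(\zeta|_H).
\]

\begin{lemma}
\label{lem:estimates}
There are constants $c,C>0$ such that the following hold for all $n,j\ge0$:
\begin{enumerate}
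\item If $y\in H\smallsetminus\St_G(j)$, then $\omega_n(y)<L_{n+j}$. In particular, $\omega_n$ is integral.
\item If $y\in X^j*K$, then $\omega_n(y)\ge c\lambda^{n+j}$.
\item If $y\in H$, then $\omega_n(y)\ge c\lambda^{n-n_0}$.
\item $\rho(\omega_n)\le C\lambda^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element that fixes $0^n$ and has section $y\notin\St_G(j)$ there does not lie in $\St_G(n+j)$, and hence not in $D_{L_{n+j}}(G)$.
By \eqref{eq:iterate}, this proves (i).

As $K'$ is open, it contains $X^{j_1}*K$ for some $j_1$.
Put $c=\lambda^{-j_0-j_1}$.
By Proposition~\ref{prop:sandwich}, for $m\ge j_0+j_1$ we have
\[
X^m*K\le X^{m-j_1}*K'\le D_{L_{m-j_0-j_1}}(G).
\]
Thus $\zeta\ge c\lambda^m$ on $X^m*K$.
For smaller $m$ this is also true, since $\zeta\ge1$.
Now (ii) follows by taking $g=0^n*y$ in \eqref{eq:iterate}.
In (iii) we may assume that $n\ge n_0$.
Write $y=h|_{0^{n_0}}$, where $h\in K$ fixes $0^{n_0}$, and take $g=0^{n-n_0}*h$.

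For (iv), note that $\rho(\omega_0)$ is finite, by Lemma~\ref{lem:schreier} applied to $H\le G$.
The algebra $\gr_{\omega_{n+1}}H$ is a graded quotient of $\gr_{\omega_n}P$.
We have $|H:P|\le p^k$, and $\omega_n<L_{n+1}$ outside $P$ by (i).
So Lemma~\ref{lem:schreier} gives
\[
\rho(\omega_{n+1})\le\rho(\omega_n)+k(p-1)L_{n+1}.
\]
Since $L_n\asymp\lambda^n$ and $\lambda>1$, summing over $n$ proves (iv).
\end{proof}

Choose $j$ with $c\lambda^j>C$, and put $N=X^j*K$, an open normal subgroup of $H$.
Let $S\subseteq H\smallsetminus\{1\}$ be a finite generating set of $H$ that meets every non-trivial coset of $N$.
For a vector $u\in\R_{>0}^S$, let $\omega[u]$ be the pointwise infimum of all filtrations $\omega$ of $H$ with $\omega(s)\ge u_s$ for every $s\in S$.
All of these are at least $\min_s u_s$ on $H$, and it follows that $\omega[u]$ is itself a filtration.

\begin{lemma}
\label{lem:parameters}
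With this notation, the following hold:
\begin{enumerate}
\item If $u_n=\omega_n|_S$, then $\omega_n=\omega[u_n]$ for all $n$.
\item For every $u\in\R_{>0}^S$, each finite value of $\omega[u]$ is a linear combination of the $u_s$ with non-negative integer coefficients.
\end{enumerate}
\end{lemma}

\begin{proof}
(i)
By Lemma~\ref{lem:estimates}, $\omega_n>C\lambda^n\ge\rho(\omega_n)$ on $N$.
Hence every non-zero homogeneous element of $\gr_{\omega_n}H$ of degree at most $\rho(\omega_n)$ is the class of an element of $S$.
So the classes of the elements of $S$ generate $\gr_{\omega_n}H$, and the component of degree $i$ is spanned by iterated $p$th powers of Lie monomials in these classes.

Put $\omega'=\omega[u_n]$, so that $\omega'\le\omega_n$.
Each of the spanning elements of degree $i$ is represented by the corresponding word in commutators and powers, on which $\omega'\ge i$.
Thus $H_{\omega_n,i}=H_{\omega',i}\,H_{\omega_n,i+1}$ for all $i$.
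Iterating, we get $H_{\omega_n,i}=H_{\omega',i}\,H_{\omega_n,m}$ for all $m>i$.
The closed subgroups $H_{\omega_n,m}$ have trivial intersection, so $H_{\omega_n,i}=H_{\omega',i}$ by compactness.
Hence $\omega'=\omega_n$.

(ii)
Let $\Sigma$ be the additive semigroup generated by the $u_s$; it has only finitely many elements in each bounded interval.
Round every finite value of $\omega[u]$ down to $\Sigma$.
Since $\Sigma$ is closed under addition, the result is again a filtration, and its value at $s$ is at least $u_s$.
By minimality it is equal to $\omega[u]$.
\end{proof}

\subsection{The eigenvector}

The construction of a fixed point below is a standard argument of nonlinear Perron-Frobenius theory; cf.\ \cite{GG}.

\begin{proof}[Proof of part (iii) of Theorem~\ref{thmA}]
For $u\in\R_{>0}^S$, define
\[
\Psi(u)=\lambda^{-1}\,(F\omega[u])|_S.
\]
The map $\Psi$ preserves the coordinatewise order, and $\Psi(tu)=t\Psi(u)$ for $t>0$.
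If $z_n=\lambda^{-n}u_n$, then $\Psi(z_n)=z_{n+1}$ by Lemma~\ref{lem:parameters}.
Every $u$ lies between two positive multiples of $z_0$, so $\Psi$ maps $\R_{>0}^S$ into itself.
It is continuous, because the inequalities $(1-\epsilon)u\le u'\le(1+\epsilon)u$ are preserved by $\Psi$.
By (i) and (iii) of Lemma~\ref{lem:estimates}, the vectors $z_n$ lie in a compact subset of $\R_{>0}^S$.

Let $y_m=\sup_{n\ge m}z_n$ and $y=\lim_m y_m$, both taken coordinatewise.
Then $\Psi(y_m)\ge y_{m+1}$, and so $\Psi(y)\ge y$.
Hence the sequence $\Psi^n(y)$ is non-decreasing.
It is bounded, since $y\le tz_0$ for some $t$, and then $\Psi^n(y)\le tz_n$.
Its limit $u\in\R_{>0}^S$ satisfies $\Psi(u)=u$.

Thus $\lambda u_s=(F\omega[u])(s)$ for every $s\in S$.
By the definition of $F$, this number is a value of $\omega[u]$.
By (ii) of Lemma~\ref{lem:parameters}, there is a matrix $M$ with non-negative integer entries such that
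\[
Mu=\lambda u.
\]
As $u$ is strictly positive, $\lambda$ is the spectral radius of $M$.
By Perron-Frobenius theory, every eigenvalue of $M$ of absolute value $\lambda$ is $\lambda$ times a root of unity.
So for a suitable $m\ge1$, all eigenvalues of $M^m$ other than $\lambda^m$ have smaller absolute value, and $\lambda^m$ is a Perron number.
\end{proof}

\section{Groups of finite width}
\label{sec:width}

In view of Theorem~\ref{thmA} and Corollary~\ref{cor:onelevel}, what is missing for Theorem~\ref{thmB} is an upper bound for central sections in the uniserial case.
A finite quotient of an abstract group of $p$-type is not assumed to be a $p$-group, so we treat each prime separately.

\begin{proposition}
\label{prop:central}
Let $G$ be just infinite, of $p$-type, and regular branch over $K$.
If every $V_n$ is uniserial, then
\[
|N:[N,G]|\le|G:X*K''|<\infty
\]
for every normal subgroup $N$ of $G$.
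\end{proposition}

\begin{proof}
Put $M=X*K''$ and $B=G/M$.
By Lemma~\ref{lem:normal}, $M$ is a non-trivial normal subgroup, so $B$ is finite.
Let $N\ne1$, and let $n$ be the largest integer with $N\le\St_G(n)$.
Then $X^{n+1}*K'\le N$, and hence $X^n*M\le[N,G]$.
Taking sections on level $n$ embeds $\tilde G=G/(X^n*M)$ in the wreath product $B\wr G_n=B^{X^n}\rtimes G_n$.
The image $\tilde N$ of $N$ lies in the base group.

Let $q$ be a prime, let $R$ be a Sylow $q$-subgroup of $\tilde N$, and let $S$ be a Sylow $p$-subgroup of $N_{\tilde G}(R)$.
By the Frattini argument, $N_{\tilde G}(R)$ maps onto the $p$-group $G_n$, and therefore so does $S$.
The $q$-part of $|N:[N,G]|$ is at most $|R:[R,S]|$.
So it suffices to bound this index by the $q$-part of $|B|$.

If $q\ne p$, then $R=[R,S]\,C_R(S)$.
Since $S$ is transitive on $X^n$, the projection of $C_R(S)$ to one coordinate is injective, and the bound follows.

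If $q=p$, then $R\le S$.
Let $P$ be a Sylow $p$-subgroup of $B$, of order $p^t$.
After conjugating in $B\wr G_n$, we may assume that $S\le P\wr G_n$.
A chief series $P=P_0>\cdots>P_t=1$ gives an $S$-invariant series of $P^{X^n}$ whose factors $P_j^{X^n}/P_{j+1}^{X^n}$ are isomorphic to $V_n$.
The image of $R\cap P_j^{X^n}$ in such a factor is a submodule $U$, and the image of $[R,S]\cap P_j^{X^n}$ contains $UI$.
By uniseriality, $|U:UI|\le p$.
Hence $|R:[R,S]|\le p^t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Clearly (iii) implies (i) and (ii).
Each of these implies $\alpha\le1$ in Theorem~\ref{thmA}, and hence (iv).
If $\lambda=d$, then $L_n=d^n$ for all $n$ by Proposition~\ref{prop:mult}, which is (v).
Proposition~\ref{prop:central} shows that (v) implies (iii).
Finally, (v) and (vi) are equivalent by Corollary~\ref{cor:onelevel}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
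If $d=2$, the sign of the permutation induced by $g$ on level $r+1$ is $(-1)^{\theta_r(g)}$.
So (i) follows from Theorem~\ref{thmB} and Corollary~\ref{cor:onelevel}.

If $t\in G$ is transitive on $X^n$, then $V_n\cong\F_p[t]/(t-1)^{d^n}$ as a $\langle t\rangle$-module, so $V_n$ is uniserial.
This gives the first assertion of (ii).

The generalised Fabrykowski-Gupta group of degree $d\ge3$ is $G=\langle a,b\rangle$, acting on the tree over $X=\Z/d\Z$ as follows.
The element $a$ adds $1$ to the first letter of a word, and $b$ fixes the first level and has sections $b|_0=b$, $b|_1=a$, and $b|_x=1$ otherwise.
Both have order $d$, so every $\gamma_i(G)$ has finite index.
The element $(ab)^d$ fixes the first level, and its sections there are conjugate to $ab$.
By induction, $ab$ is transitive on every level.

The sections of $[b,a]$ at $0$ and $2$ are $b^{-1}$ and $a$.
Thus $G'\le\St_G(1)$ projects onto $G$ at every vertex of the first level.
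As $[b,b^a]=1*[a,b]$, it follows that $X*G'\le G'$, and then that $G''\ge[X*G',G']=X*\gamma_3(G)$.
So $G$ is regular branch over $G'$, and it is just infinite by Lemma~\ref{lem:normal}.
If $d$ is a power of $p$, then $G$ is of $p$-type, and the first assertion applies.
\end{proof}

\section{On the values of \texorpdfstring{$\lambda$}{lambda}}
\label{sec:values}

This section is devoted to Theorem~\ref{thmD}.
We compute $\lambda$ for a family of spinal groups, give a condition for them to be regular branch, and then choose the parameters.

Let $X=\F_p^k$, and let $A\cong\F_p^k$ be the group of automorphisms of $\TT$ that translate the first letter of a word and leave the other letters unchanged.
We identify $A$ with $X$, and write $a_1,\ldots,a_k$ for its standard basis.
Given a map $f=(f_1,\ldots,f_k)\colon X\to A$ with $f(0)=0$, define $b$ to fix the first level and to have sections
\[
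b|_0=b,\qquad b|_x=f(x)\quad\text{for }x\ne0.
\]
Then $b^p=1$.
Let $G_f$ be the closure of $\langle A,b\rangle$, a self-similar pro-$p$ group.
If $g$ fixes the first level and $a\in A$, then $(g^a)|_x=g|_{x-a}$.

We regard each $f_i$ as a polynomial in $x_1,\ldots,x_k$ with all exponents less than $p$.
Given weights $w_1,\ldots,w_k>0$, the monomial $x^m$ has degree $\deg x^m=\sum_j m_jw_j$.

\begin{proposition}
\label{prop:formula}
Suppose that each $f_i$ has a unique monomial $x^{m(i)}$ of highest degree, and that these $k$ monomials are distinct and different from $(x_1\cdots x_k)^{p-1}$.
Suppose also that $\beta,\mu>0$ satisfy
\begin{equation}
\label{eq:eigen}
(\mu-1)\beta=(p-1)\sum_{j=1}^k w_j,
\qquad
\mu w_i=\beta+\deg x^{m(i)}\quad(1\le i\le k).
\end{equation}
Then $G_f$ is level-transitive and $\lambda(G_f)=\mu$.
\end{proposition}

\begin{proof}
Write $G=G_f$.
Let $\Delta_j$ be the operator $h(x)\mapsto h(x-a_j)-h(x)$, and put $\Delta^m=\prod_j\Delta_j^{m_j}$.
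Then $\Delta^m$ kills every monomial that is not divisible by $x^m$, and maps $x^m$ to a non-zero constant.
Suppose that a monomial of $f_l$ is divisible by $x^{m(i)}$.
Then either $l=i$ and this monomial is $x^{m(i)}$, or $\deg x^{m(l)}>\deg x^{m(i)}$, that is, $w_l>w_i$.
Consequently, for every $x\in X$,
\begin{equation}
\label{eq:triangular}
(\Delta^{m(i)}f)(x)\in\F_p^{\times}a_i+\langle a_l\mid w_l>w_i\rangle.
\end{equation}
In particular, the values of $f$ span $A$.
So $\St_G(1)$ projects onto $G$ at every vertex of the first level.
Hence $G$ is level-transitive and $G^{(1)}=G$, and the operator $F$ of Subsection~\ref{subsec:filtrations} is defined for $H=G$.

\emph{Upper bound.}
Regard $V_n$ as the space of functions of the letters $x^{(0)},\ldots,x^{(n-1)}$ of a word, and give the coordinate $x_i^{(j)}$ the weight $\mu^jw_i$.
By \eqref{eq:eigen}, all degrees lie between $0$ and $(\mu^n-1)\beta$.
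The generator $a_i$ adds $1$ to $x_i^{(0)}$.
The generator $b$ fixes $x^{(0)}$ and, for $j\ge1$, adds to $x_i^{(j)}$ the function
\[
\delta(x^{(0)})\cdots\delta(x^{(j-2)})\,f_i(x^{(j-1)}),
\]
where $\delta$ is the indicator function of $0\in X$.
The degree of this function is at most
\[
(\mu^{j-1}-1)\beta+\mu^{j-1}(\mu w_i-\beta)=\mu^jw_i-\beta.
\]
Thus $s-1$ lowers degrees by at least $\eta=\min\{\beta,w_1,\ldots,w_k\}$ for each generator $s$, and then so does every element of $I$.
Hence $L_n\le1+(\mu^n-1)\beta/\eta$.

\emph{Lower bound.}
Let $\omega$ be a filtration of $G$, and let $\kappa>0$ satisfy $\omega(b)\ge\kappa\beta$ and $\omega(a_i)\ge\kappa w_i$ for all $i$.
We claim that $F\omega$ satisfies the same inequalities with $\kappa\mu$ in place of $\kappa$.

For an exponent vector $m$, let $g_m\in\St_G(1)$ be the iterated commutator of $b$ with $m_1$ copies of $a_1$, then $m_2$ copies of $a_2$, and so on.
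Then $\omega(g_m)\ge\kappa(\beta+\deg x^m)$.
The section $g_m|_x$ is a word in the elements $b|_{x-t}$, where $t$ runs over the box $\{t\mid 0\le t_j\le m_j\}$.

For $m=m(i)$ this box is a proper subset of $X$.
If $x$ lies outside it, then all these elements belong to $A$, and $g_m|_x=(\Delta^mf)(x)$.
A conjugate of $g_m$ by an element of $A$ has this section at $0$.
So $F\omega\ge\kappa\mu w_i$ on the element \eqref{eq:triangular}.
By downward induction on $w_i$, we get $(F\omega)(a_i)\ge\kappa\mu w_i$ for all $i$.

Now let $m=(p-1,\ldots,p-1)$, so that $\omega(g_m)\ge\kappa\mu\beta$.
The operator $\Delta^m$ is the sum of all translations.
Also $\sum_xf(x)=0$, because $x^m$ does not occur in any $f_i$.
Working in the elementary abelian group $G/G'$, we find that $g_m|_0=bc$ with $c\in G'$.
Hence $(F\omega)(bc)\ge\kappa\mu\beta$.
The group $G'$ is the normal closure of the elements $[b,a_i]$.
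So if $(F\omega)(b)$ is finite, then $(F\omega)(c)>(F\omega)(b)$, and $(F\omega)(b)=(F\omega)(bc)$.
This proves the claim.

Apply the claim repeatedly, starting with the Zassenhaus filtration $\zeta$ and a small $\kappa$.
By \eqref{eq:iterate}, there is $g\in G$ that fixes $0^n$, with $g|_{0^n}=a_1$ and $\zeta(g)\ge\kappa w_1\mu^n$.
As $g\notin\St_G(n+1)$, it follows that $L_{n+1}>\kappa w_1\mu^n$.
\end{proof}

\begin{remark}
For $k=1$ and $p$ odd, $G_f$ is the closure of the GGS-group with defining vector $(f(1),\ldots,f(p-1))$.
If $f$ has ordinary degree $m$ with $1\le m\le p-2$, then $G_f$ is regular branch \cite{FZ}, and \eqref{eq:eigen} gives $(\lambda-1)(\lambda-m)=p-1$.
For the Gupta-Sidki $3$-group we have $m=1$ and $\lambda=1+\sqrt2$, in agreement with \cite{Bartholdi}.
\end{remark}

\begin{lemma}
\label{lem:branch}
Suppose that for every $t\in X\smallsetminus\{0\}$ the pairs $(f(x),f(x+t))$, with $x\in X\smallsetminus\{0,-t\}$, span $A\times A$.
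Then $G=G_f$ is regular branch over $\gamma_3(G)$.
\end{lemma}

\begin{proof}
Let $t\ne0$.
The sections of $b^{-x}$ at the vertices $0$ and $t$, where $b^{-x}$ denotes the conjugate of $b$ by $-x\in A$, are $b|_x$ and $b|_{x+t}$.
So the image of $\St_G(1)$ under $g\mapsto(g|_0,g|_t)$ contains $A\times A$, $(b,f(t))$, and $(f(-t),b)$.
Hence this image is $G\times G$.
In particular, $G$ is level-transitive.

Since $A$ is abelian, the first-level sections of $[b,b^t]$ are trivial outside $\{0,t\}$.
Given $y\in G$, choose $g\in\St_G(1)$ with $g|_0=y$ and $g|_t=1$.
Then
\[
[b,b^t,g]=0*[b,f(-t),y].
\]
The subgroup $R=\{h\in G\mid 0*h\in\gamma_3(G)\}$ is normal in $G$, and we have shown that all the elements $[b,f(-t)]$ are central modulo $R$.
Their normal closure is $G'$, so $\gamma_3(G)\le R$.
Conjugating by $A$, we get $X*\gamma_3(G)\le\gamma_3(G)$.
Finally, $\gamma_3(G)$ has finite index, as $G$ is generated by finitely many elements of order $p$.
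\end{proof}

The hypothesis of this lemma can always be met by changing terms of low degree.

\begin{lemma}
\label{lem:random}
Let $k\ge9$, and let $h_1,\ldots,h_k\colon X\to\F_p$ vanish at $0$.
Then there are polynomials $q_1,\ldots,q_k$ of ordinary degree at most $3$, without constant term, such that $f=(h_1+q_1,\ldots,h_k+q_k)$ satisfies the hypothesis of Lemma~\ref{lem:branch}.
\end{lemma}

\begin{proof}
Choose the $q_i$ independently and uniformly at random among such polynomials.
The hypothesis fails only if there are $t\ne0$ and $(c,c')\ne0$ in $\F_p^k\times\F_p^k$ such that
\begin{equation}
\label{eq:bad}
\sum_{i=1}^k\big(c_if_i(x)+c_i'f_i(x+t)\big)=0
\qquad\text{for all }x\in X\smallsetminus\{0,-t\}.
\end{equation}
Fix $t$, $c$, and $c'$, choose $i$ with $(c_i,c_i')\ne0$, and fix all $q_l$ with $l\ne i$.
Take linear coordinates $y_1,\ldots,y_k$ on $X$ in which $t=(1,0,\ldots,0)$.
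For $2\le j<l\le k$, the linear map $q\mapsto c_iq(x)+c_i'q(x+t)$ sends $y_1y_jy_l$ to
\[
\big((c_i+c_i')y_1+c_i'\big)\,y_jy_l.
\]
These $\binom{k-1}{2}$ functions are linearly independent and vanish at $0$ and $-t$.
Hence \eqref{eq:bad} holds with probability at most $p^{-\binom{k-1}{2}}$.
There are fewer than $p^{3k}$ triples $(t,c,c')$, and $\binom{k-1}{2}>3k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
By Lind's theorem \cite{Lind}, the Perron number $\nu$ is the spectral radius of a primitive matrix $B$ with non-negative integer entries, say of size $s\times s$.
Let $u$ be a positive vector with $Bu=\nu u$.
Put $\mu=\nu^N$ and $M=B^N$.
All entries of $M$ tend to infinity with $N$.
Define
\[
\beta=2(p-1)\sum_{l=1}^s u_l,
\qquad
n_j=2\Big(\sum_{l=1}^s M_{lj}-1\Big),
\qquad
e_{lj}=M_{lj}-2(p-1).
\]
From $Mu=\mu u$ we get
\begin{equation}
\label{eq:choice}
(\mu-1)\beta=(p-1)\sum_{j=1}^s n_ju_j,
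\qquad
\mu u_l=\beta+\sum_{j=1}^s e_{lj}u_j.
\end{equation}
Let $k=n_1+\cdots+n_s$.
Divide the variables $x_1,\ldots,x_k$ into $s$ types, with $n_j$ variables of type $j$, each of weight $u_j$.
For all large $N$ we have
\[
k\ge9,\qquad
4\le e_{lj}\le n_j/2,\qquad
\binom{\max_jn_j}{4}\ge k,\qquad
\mu u_l-\beta>3\max_ju_j.
\]

If $x_i$ has type $l$, choose a square-free monomial $x^{m(i)}$ that involves exactly $e_{lj}$ variables of type $j$, for every $j$.
There are $\prod_j\binom{n_j}{e_{lj}}\ge k$ possibilities, so we can make the $k$ monomials distinct.
None of them involves all the variables.
By \eqref{eq:choice}, the equations \eqref{eq:eigen} hold.

Apply Lemma~\ref{lem:random} with $h_i=x^{m(i)}$, and let $f$ be the resulting map.
Every monomial of $q_i$ has degree at most $3\max_ju_j$, which is less than $\deg x^{m(i)}$.
So Proposition~\ref{prop:formula} gives $\lambda(G_f)=\nu^N$, and $G_f$ is a finitely generated regular branch pro-$p$ group by Lemma~\ref{lem:branch}.
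\end{proof}

\end{document}
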